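\documentclass[11pt]{article}
\usepackage[totalwidth=480pt,totalheight=680pt]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}
\newcommand{\G}{\mathcal G}
\newcommand{\N}{\mathcal N}
\newcommand{\A}{\mathcal A}
\newcommand{\Sg}{\mathcal S}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\EE}{\mathbb E}
\newcommand{\e}{\mathsf e}
\newcommand{\dd}{\mathsf d}
\newcommand{\X}{\mathsf X}
\newcommand{\eps}{\varepsilon}
\newcommand{\lan}{\langle}
\newcommand{\ran}{\rangle}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\rep}{rep}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\curl}{curl}

\begin{document}
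\title{The Hydrodynamic Limit of Glauber Dynamics for Periodic Dimer Models with Frozen and Gaseous Facets}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the Glauber dynamics of a weighted periodic planar bipartite dimer model converges, under diffusive scaling, to the anisotropic mean curvature flow predicted by Spohn. The graph is subject only to a mild nondegeneracy condition, the weights are arbitrary, and the profile may contain frozen and gaseous facets. Examples are domino tilings, the two-periodic Aztec diamond and the square-octagon lattice. The Green--Kubo mobility is shown to be positive and continuous at all non-integer interior slopes, and to vanish at gaseous slopes. The proof uses neither a spectral gap estimate nor an auxiliary dynamics of gradient type. It rests on entropy and Dirichlet form bounds for controlled processes on a mesoscopic torus, and on a divergence free flow in configuration space that comes from the translation symmetry of the Kasteleyn matrix.
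\end{abstract}

\section{Introduction and Notation}

Let $\G$ be a connected, locally finite, $\ZZ^2$-periodic bipartite graph in the plane, with faces bounded by simple cycles and with periodic positive edge weights. A \emph{cover} is a $\{0,1\}$-valued function $\eta$ on the edges with sum one at every vertex. Orient each edge $e$ from white to black and let $f_e^+,f_e^-$ be the faces to its left and right. Fix a periodic cover $\eta^0$. A \emph{height function} is an integer valued function $h$ on the faces such that
\begin{equation}\label{height}
\eta_e\doteq\eta^0_e+h(f_e^+)-h(f_e^-)\ge0\quad\text{for all }e.
\end{equation}
This identifies covers with height functions modulo constants. Fix a face $f_0$, call its translates \emph{reference faces}, and write $h(x)=h(f_0+x)$ and $\nabla h(x)=(h(x+\e_i)-h(x))_{i=1,2}$. For a $\ZZ^2$-periodic cover $\nabla h$ is a constant, its slope. The convex hull $\N$ of these slopes is the Newton polygon.

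We assume that $\N$ has nonempty interior $\N^\circ$, that each edge is used by a $\ZZ^2$-periodic cover, and that each corner of $\N$ is the slope of only one such cover. This holds for the square, hexagonal and square-octagon lattices, with any period and any weights.

In the \emph{Glauber dynamics} on a finite set $\Lambda$ of faces, each $f\in\Lambda$ has two Poisson clocks with periodic rates $r_f^+,r_f^->0$. When one rings, $h(f)$ is replaced by $h(f)\pm1$, provided the result is a height function. The ratio $r_f^+/r_f^-$ is the factor by which raising $f$ changes the weight of a cover, so that the dimer measure is reversible. For dominoes such a \emph{flip} rotates two adjacent parallel tiles. Our aim is to find the limit of
\[
H^N(t,x)\doteq N^{-1}h_{N^2t}(\lfloor Nx\rfloor)
\]
when $\Lambda$ has diameter of order $N$.

Spohn \cite{spohn} predicted that reversible interface dynamics obey
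\begin{equation}\label{pde}
\partial_tH=\mu(\nabla H)\,\sigma''(\nabla H):D^2H,
\end{equation}
where $\sigma$ is the surface tension and the mobility $\mu$ is given by a Green--Kubo formula. Funaki and Spohn \cite{fs} proved this for the convex Ginzburg--Landau $\nabla\phi$ model, where $\mu$ is constant. For discrete surfaces the closest earlier result is due to Laslier and Toninelli \cite{lt18}. They treat the long-jump dynamics of \cite{lrs} on uniform lozenge tilings of a torus, started from smooth profiles without frozen regions. That dynamics has a gradient structure which the Glauber dynamics lacks. For the Glauber dynamics of uniform tilings, equilibration times are known up to factors $N^{o(1)}$ in certain domains \cite{cmt,lt15,at}; see \cite{ton} for a survey.

A general periodic dimer model presents two further difficulties. No long-jump companion is known for it. It also has gaseous phases \cite{kos}, that is, smooth facets at whose slopes $\sigma$ has a cusp. The central region of the two-periodic Aztec diamond \cite{cj} is the standard example.

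Here we derive \eqref{pde} for all the models above. Our starting point is the method of Banerjee, Budhiraja and Perlmutter \cite{bbp}. They represent exponential asymptotics as a control problem, and analyse the controlled processes through bounds on their relative entropies and Dirichlet forms. We apply this method to a weakly driven dynamics on a torus of side about $(N\log N)^{1/2}$, and obtain a travelling wave with prescribed curvature. The error probability is so small that such waves can be used as barriers at all points of space and time simultaneously. The limit is then identified as a viscosity solution, in the spirit of \cite{bs} and of work on monotone growth models \cite{rez,zhang}.

The sharp lower bound on the Dirichlet form needs two ingredients. The first is a divergence free flow on the set of covers which raises the surface on average. We build it by moving a pair of monomers. It was suggested by the identity of Chhita and Ferrari \cite{cf}, which expresses a growth speed on the hexagonal lattice as an entry of the inverse Kasteleyn matrix. The second is a version of Varadhan's decomposition of closed forms, which is usually derived from a spectral gap \cite{var,bansas}. We derive it from a Perron--Frobenius argument for the Laplacian on one-forms, an analogue of the operator of Helffer and Sj\"ostrand \cite{hs}.

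\medskip\noindent{\em Notation.} Vertices, edges and faces are grouped periodically into cells indexed by $\ZZ^2$, and $x_f$ is the cell of $f$. Distances $|\cdot|$ between cells are in the supremum norm. A function is local if it depends on finitely many $\eta_e$, and $\tau_xF$ is the translate of $F$. Relative entropy is $\Ent(\cdot\|\cdot)$. Large and small positive constants are denoted by $C$ and $\kappa$, and may change from line to line.

\subsection{Height Functions and Equilibrium Measures}

Let $\Phi(z)\doteq\max_{p\in\N}p\cdot z$, and let $\dd(f,f')$ be the maximum of $h(f')-h(f)$ over height functions. By \eqref{height}, $\dd$ is the directed distance in the dual graph in which a step from $f_e^+$ to $f_e^-$ has length $\eta_e^0$. For a corner $p$ of $\N$, let $h_p$ be a height function of the periodic cover of slope $p$. The next lemma is proved in Section \ref{sec:elem}.

\begin{lemma}\label{elem}
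\begin{enumerate}[(a)]
\item The heights at time $t$ are increasing functions of the initial values, of the boundary values and of the set of upward rings, and decreasing functions of the set of downward rings. For a deterministic initial state, increasing events are positively correlated.
\item Two height functions $h,h'$ that differ at finitely many faces are joined by downward flips from $h$ to $h\wedge h'$ followed by upward flips to $h'$.
\item $\dd(f,f')=\Phi(x_{f'}-x_f)+O(1)$.
\item Let $p$ be a corner of $\N$. Up to constants, $h_p$ is the only height function of slope $p$ whose cover is periodic under a full rank sublattice. There are linearly independent $z,z'\in\ZZ^2$ such that $h-h_p$ does not decrease from $f$ to $f+z$ or to $f+z'$, whenever $h$ satisfies \eqref{height} within distance $C$ of $f$.
\end{enumerate}
\end{lemma}

For $B\in\RR^2$, multiplying the weight of a cover by $\exp(B\cdot\sum_x\nabla h(x))$ amounts to a periodic change of edge weights. Let $\mathfrak f(B)$ be the limiting logarithm of the torus partition function per cell, and let $\sigma$ be the Legendre transform of $\mathfrak f$. Let $K^B(k)$, $k\in(\RR/2\pi\ZZ)^2$, be the Fourier symbol of the real Kasteleyn matrix. Up to a linear function of $B$, $\mathfrak f(B)$ is the mean of $\log|\det K^B(k)|$. We use the following known facts.

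\begin{enumerate}[({K}1)]
\item \cite{she,kos} For $u\in\N^\circ$ there is a unique ergodic Gibbs measure $\pi_u$ of slope $u$. It is the only translation invariant measure with mean slope $u$ and minimal specific free energy $\sigma(u)$.
\item \cite{kos} On $\N_r\doteq\N^\circ\setminus\ZZ^2$ the function $\sigma$ is analytic and $\sigma''>0$. For $u\in\N_r$ put $K_u=K^{\nabla\sigma(u)}$ and $P_u=\det K_u$. Then $P_u$ has exactly two zeros $\pm k(u)$, it is a local diffeomorphism into $\mathbb C$ at each of them, and $k(u)\in\pi u+\pi\ZZ^2$ can be chosen locally continuously. The measure $\pi_u$ is determinantal, with inverse Kasteleyn matrix of symbol $K_u(k)^{-1}$.
\item \cite{kos} At $p\in\N^\circ\cap\ZZ^2$, either $\sigma$ is differentiable or $p$ is \emph{gaseous}. In the latter case the variance of $h(x)-h(0)$ under $\pi_p$ is bounded in $x$.
\item \cite{ckp,she,kuc} Let $S$ be a square, and consider the dimer measure in $NS$ with boundary values $p\cdot x+O(1)$, where $p\in\N^\circ$. Let $H$ be smooth, with $\nabla H\in\N^\circ$ and $H=p\cdot x$ on $\partial S$. Any uniform neighbourhood of $H$ contains the rescaled height with probability at least $\exp(-N^2\int_S(\sigma(\nabla H)-\sigma(p))-o(N^2))$.
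\end{enumerate}

\subsection{Mobility and the Limit Equation}

Let $U_f$ be the set of covers in which $f$ can be raised. Let $T_f$ raise or lower $f$, whichever is possible, and be the identity if neither is. Put $\partial_fF=F\circ T_f-F$. A \emph{form} is a translation covariant family $\theta=(\theta_f)$ of functions of $\eta$, with $\theta_f=0$ off $U_f$. Define
\[
\lan\theta,\zeta\ran_u\doteq\sum_{f:\,x_f=0}r_f^+\pi_u(\theta_f\zeta_f),\qquad
\dv_fF\doteq r_f^+F-r_f^-F\circ T_f .
\]
If $F$ vanishes off $U_f$, reversibility gives $\pi_u(F'\dv_fF)=-r_f^+\pi_u(F\,\partial_fF')$.

For local $F$ let $\Gamma_F=\sum_x\tau_xF$, and let $V=\sum_xh(x)$. These formal sums define forms $(dF)_f=1_{U_f}\partial_f\Gamma_F$ and $(dV)_f=1_{U_f}\partial_fV$. The mobility is given by the variational version of the Green--Kubo formula,
\begin{equation}\label{gk}
\mu(u)\doteq\inf_{F\text{ local}}\|dV+dF\|_u^2 .
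\end{equation}
On $\N_r$ we set $\A(u)\doteq\mu(u)\sigma''(u)$.

Let $\Omega\subset\RR^2$ be bounded, open and equal to the interior of its closure. Consider a continuous function $H$ on $[0,\infty)\times\RR^2$ with $H(t,x)-H(t,y)\le\Phi(x-y)$, and with $H(t,x)=H_0(x)$ if $t=0$ or $x\notin\Omega$. We call $H$ a \emph{viscosity solution} of \eqref{pde} with data $H_0$ if the following hold at every local maximum of $H-\phi$ in $(0,\infty)\times\Omega$, for every $\phi\in C^2$, and the reverse inequalities hold at local minima.
\begin{enumerate}[({V}1)]
\item If $\nabla\phi\in\N_r$, then $\partial_t\phi\le\A(\nabla\phi):D^2\phi$.
\item If $\phi(t,x)=p\cdot x+\phi_0(t)$ with $p\in\N^\circ\cap\ZZ^2$, then $\partial_t\phi\le0$.
\end{enumerate}
No condition is imposed when $\nabla\phi\in\partial\N$.

\subsection{Statement of the Main Result}

Let $\Lambda_N$ be a set of faces within distance $o(N)$ of $N\Omega$. Assume that for each compact $\Omega'\subset\Omega$ and large $N$ it contains all faces with $x_f\in N\Omega'$.

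\begin{thm}\label{main}
Run the Glauber dynamics in $\Lambda_N$ from height functions on $\G$ such that $H^N(0,\cdot)\to H_0$ locally uniformly. Then \eqref{pde} has a unique viscosity solution $H$ with data $H_0$, and for every $T<\infty$,
\[
\sup_{t\le T}\,\sup_{x\in\overline\Omega}|H^N(t,x)-H(t,x)|\to0\quad\text{in probability.}
\]
\end{thm}

\begin{rem}
Suppose that $H=p\cdot x+b(t)$ on a space-time cylinder, with $p$ gaseous. Then $b$ is constant by {\rm(V2)}. Thus a gaseous facet evolves only through the motion of its boundary. In the $L^2$ subgradient flow of $\int\sigma(\nabla H)$, by contrast, facets can move in the normal direction.
\end{rem}

\noindent{\em Organization.} Section \ref{sec:main} deduces Theorem \ref{main} from four results, of which the principal one is the construction of travelling waves in Theorem \ref{wave}. That theorem is proved in Section \ref{sec:wave}. Its proof uses the bounds for controlled processes of Section \ref{sec:ent}, the flows of Section \ref{sec:flow} and the equilibrium estimates of Section \ref{sec:eq}. Sections \ref{sec:facet} and \ref{sec:uniq} treat facets and uniqueness, and Section \ref{sec:elem} proves Lemma \ref{elem}.

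\section{Proof of Theorem \ref{main}}\label{sec:main}

The three assertions of the first result are proved in Sections \ref{sec:complflow}, \ref{sec:control} and \ref{sec:facet}, respectively.

\begin{thm}\label{mob}
The mobility is strictly positive on $\N_r$, continuous on $\N_r$, and zero at gaseous slopes.
\end{thm}

Given $\ell\in\mathbb N$, call a slope $v$ \emph{admissible} if $\ell v\in\ZZ^2+(\frac12,\frac12)$.

\begin{thm}\label{wave}
Let $u\in\N_r$, let $X$ be a symmetric matrix, and let $\eps>0$. There are $L,\delta>0$ such that the following holds for all large $\ell$ and all admissible $v$ with $|v-u|\le\delta$, where $a\doteq L\log\ell$. There is a process of height functions, driven in $\{|x|\le\ell/4\}$ by independent clocks of rates $r_f^\pm$, such that with probability at least $1-\ell^{-12}$,
\begin{equation}\label{waveeq}
\Big|h_{\ell^2t}(x)-v\cdot x-a\Big(\frac{x\cdot Xx}{2\ell^2}+t\,\A(u):X\Big)\Big|\le\eps a\quad\text{for all }t\le1,\ |x|\le\ell/4 .
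\end{equation}
\end{thm}

\begin{lemma}\label{tight}
Every subsequence of $\{H^N\}$ has a further subsequence that converges in law, locally uniformly, to a continuous limit. Each $H$ in the support of the limit has data $H_0$, obeys $H(t,x)-H(t,y)\le\Phi(x-y)$, and satisfies {\rm(V2)} and its reverse.
\end{lemma}

\begin{lemma}\label{uniq}
There is at most one viscosity solution with data $H_0$.
\end{lemma}

\subsection{Completing the Proof of Theorem \ref{main}}

It remains to check (V1) for $H$ in the support of a subsequential limit. Minima are treated like maxima. Suppose that $H-\phi$ has a local maximum at $(t_0,x_0)$, which we may take to be strict, with $u=\nabla\phi\in\N_r$ and $\partial_t\phi>\A(u):D^2\phi$. Derivatives of $\phi$ are evaluated at $(t_0,x_0)$ unless we say otherwise. Choose $\alpha>0$ so that
\[
X\doteq D^2\phi+2\alpha I\quad\text{satisfies}\quad\gamma\doteq\partial_t\phi-\A(u):X>0 .
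\]
Put $s=\min\{1/2,\alpha/(50\gamma)\}$ and $\eps=\gamma s/10$. Take $L,\delta$ from Theorem \ref{wave}, and choose $\ell$ with $\ell^2/a\sim N$.

To each integer time up to $(t_0+1)N^2$, each cell of $N\Omega$ and each permitted $v$, attach a copy of the process in Theorem \ref{wave}. In its square, each copy uses the clocks of the Glauber dynamics. There are $O(\ell^{10})$ copies, so with probability tending to one they all satisfy \eqref{waveeq}.

With probability bounded away from zero, $H^N$ lies in any prescribed neighbourhood of $H$. Then $H^N-\phi$ comes within $O(1/N)$ of its supremum near $(t_0,x_0)$ at a point $(t_N,x_N/N)$ that is as close to $(t_0,x_0)$ as we wish. Move the origin to the cell $x_N$ and the time $\lfloor N^2t_N-s\ell^2\rfloor$. Let $v$ be an admissible slope nearest to $\nabla\phi(t_N,x_N/N)$. By Taylor's formula there are $b\in\RR$ and $s'=s+O(\ell^{-2})$ such that
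\[
h_{\ell^2t}(x)\le b+v\cdot x+a\Big(t\,\partial_t\phi+\frac{x\cdot D^2\phi\,x}{2\ell^2}+\eps\Big),\qquad
h_{\ell^2s'}(0)\ge b+a(s'\partial_t\phi-\eps),
\]
for $t\le1$ and $|x|\le\ell/4$.

Raise the corresponding copy by $\lceil b+3\eps a\rceil$. It lies above $h$ at time $0$. Since $\alpha/25\ge2\gamma s$, it also lies above $h$ near $\{|x|=\ell/5\}$ up to time $\ell^2s'$. By Lemma \ref{elem}(a) it lies above $h$ at the origin at time $\ell^2s'$. This gives $\gamma s\le5\eps+o(1)$, a contradiction. \qed

\section{Proof of Theorem \ref{wave}}\label{sec:wave}

In Sections \ref{sec:wave}--\ref{sec:eq} we fix $u\in\N_r$, a number $L\ge1$, and a sequence of admissible pairs $(\ell,v)$ with $\ell\to\infty$ and $v\to u$. All statements hold far enough along this sequence. It suffices to prove \eqref{waveeq} in this setting, with $L$ independent of the sequence. We write $\mu=\mu(u)$ and $\beta=a/\ell^2$, and drop the subscript from $\lan\cdot,\cdot\ran_u$.

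\subsection{Equilibrium Estimates}

Let $\varphi$ be a smooth function on $\RR^2/\ZZ^2$ and put
\[
B(x)\doteq\nabla\sigma(v)+\frac a\ell\,\sigma''(v)\nabla\varphi(x/\ell).
\]
Let $\nu=\nu_\varphi$ be the dimer measure on $\G/\ell\ZZ^2$ with the extra weight $\exp\sum_xB(x)\cdot\nabla h(x)$.

Divide the torus into $M=n^2\le\ell$ rectangles $\Delta_j$ with sides $\ell/n+O(1)$ and centres $x_j$. For a function $G$ of the cells with values in $[0,1]$, let $\bar G$ be its average and put
\[
\Sigma(h)\doteq\ell^{-2}\sum_j\sum_{y\in\Delta_j}G(y)\big(h(x_j)-h(y)\big).
\]

\begin{lemma}\label{static}
There is $C_0$, independent of $L$ and of the sequence and locally uniform in $u$, and there is a slope $v'$ with $\ell|v'-v|\le C_0\log\ell$, with the following properties. Let $\nu'$ be $\nu$ conditioned on having mean slope $v'$, and let $\tilde h(x)=h(x)-v'\cdot x-a\varphi(x/\ell)$.
\begin{enumerate}[(a)]
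\item With $\nu$-probability at least $1/\ell$, the mean slope is $v'$ and $\max\tilde h-\min\tilde h\le C_0\log\ell$.
\item $\nu'(|\Sigma(\tilde h)|>C_0\log\ell)\le\ell^{-100M}$.
\item Let $\eps>0$, and let $G$ be a translate of $G_0(\cdot/\ell)$ with $G_0$ fixed and smooth. Then $\nu'(|\ell^{-2}\sum_x(G(x)-\bar G)\tilde h(x)|>\eps a)\le e^{-\kappa a^2}$.
\end{enumerate}
\end{lemma}

Choose $\delta_0>0$ with $\Phi(z)\ge u\cdot z+2\delta_0|z|$. Say that $h$ is \emph{flat at radius $r$} if $|h(x)-h(0)-u\cdot x|\le\delta_0r$ for all $|x|\le r$. Let $R$ be the least integer $r\ge R_0$ at which $h$ is flat, and let $R_y=\tau_yR$. The constant $R_0$ and the constant $C_*$ below are fixed in Section \ref{sec:flow}.

\begin{lemma}\label{good}
We have $\pi_u(R>r)\le Ce^{-\kappa r^2}$. For every $C_*$ there are sets $\Sg=\Sg_\ell$ of covers of the torus, with $\nu(\Sg^c)\le e^{-\kappa\log^2\ell}$, such that uniformly on $\Sg$,
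\[
\max_yR_y\le\log\ell,\qquad\ell^{-2}\sum_ye^{C_*R_y}\le C,\qquad
\ell^{-2}\sum_xJ(x/\ell)\,\tau_xF\to\pi_u(F)\int J
\]
for each local $F$ and each continuous $J$.
\end{lemma}

Both lemmas are proved in Section \ref{sec:eq}.

\subsection{The Driven Process and Its Controlled Versions}\label{sec:control}

Define $\psi$ by $\beta\psi(x)=-\sum_i(B_i(x)-B_i(x-\e_i))$. Then $\sum_x\psi(x)=0$ and $\psi(x)=-\sigma''(v):D^2\varphi(x/\ell)+O(1/\ell)$. Let $\nu^0$ be the dimer measure with the original weights on covers of mean slope $v'$. Summation by parts gives
\[
\nu'\propto\nu^0\exp\Big(\beta\sum_x\psi(x)(h(x)-v'\cdot x)\Big).
\]

Let $c=c_\ell$ be bounded. The \emph{driven process} is the Glauber dynamics on the torus, speeded up by $\ell^2$, in which the rates at the reference face $x$ are multiplied by $\exp(\pm\beta(\psi(x)+c)/2)$. We start it from $\nu'$ conditioned on the event in Lemma \ref{static}(a), with $\tilde h_0(0)\in[0,1)$, and call its law $\PP$. Put $Y_t=(V(h_t)-V(h_0))/(a\ell^2)$, where $V$ is now a sum over the torus.

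We use the representation $-\log\PP(E)=\min\{\Ent(\QQ\|\PP):\QQ(E)=1\}$. The minimiser $\PP(\cdot\,|E)$ is the law of the process with controlled rates, and its relative entropy is the cost of the control. The next lemma, proved in Section \ref{sec:ent}, is our counterpart of the entropy and Dirichlet form bounds of \cite{bbp}.

\begin{lemma}\label{ent}
Let $t\le1$ and $|\lambda|\le1$. Let $\QQ$ have a bounded density with respect to $\PP$, and be carried by paths that stay in $\Sg$ up to time $t$. Let $q_t$ be the law of $\eta_t$ under $\QQ$. Then, uniformly in $t,\lambda,\QQ$,
\begin{equation}\label{enteq}
\tfrac12\Ent(q_t\|\nu')+\lambda a^2(\EE_\QQ Y_t-\mu ct)\le\tfrac32\Ent(\QQ\|\PP)+C\lambda^2a^2+o(a^2).
\end{equation}
\end{lemma}

\begin{lemma}\label{conseq}
For every $\eps>0$ there is $\kappa>0$ such that, uniformly in $t\le1$ and in sets $E$ of covers,
\[
\PP(\eta_t\in E)\le\nu'(E)^{1/3}e^{o(a^2)}+e^{-\kappa\log^2\ell},\qquad
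\PP(|Y_t-\mu ct|>\eps)\le e^{-\kappa\log^2\ell}.
\]
\end{lemma}

\begin{proof}
Let $E_t$ be the event that the path stays in $\Sg$ up to time $t$. Condition $\PP$ on $E_t\cap\{\eta_t\in E\}$. Then $\Ent(q_t\|\nu')\ge-\log\nu'(E)$, so \eqref{enteq} with $\lambda=0$ bounds the probability of this event by $\nu'(E)^{1/3}e^{o(a^2)}$. Conditioning on $E_t\cap\{\pm(Y_t-\mu ct)>\eps\}$, with $\pm\lambda>0$ small, bounds the probability of that event by $e^{-\kappa a^2}$.

Let $\partial\Sg$ consist of the covers in $\Sg$ that are one flip away from $\Sg^c$. Then $\nu'(\partial\Sg)\le\ell^C\nu(\Sg^c)$. The total jump rate is $O(\ell^4)$, so
\[
\PP(E_1^c)\le\ell\,\nu(\Sg^c)+C\ell^4\,\nu'(\partial\Sg)^{1/3}e^{o(a^2)}\le e^{-\kappa\log^2\ell}.
\]
The last step uses $a=O(\log\ell)$, and is the reason for this choice of amplitude.
\end{proof}

The continuity of $\mu$ follows. Take $\varphi=0$ and $c=L=1$, so that $Y_1\to\mu(u)$ in probability along every admissible sequence with $v\to u$. Given $u_n\to u$, choose $(\ell_n,v_n)$ far along such a sequence for $u_n$. Along $(\ell_n,v_n)$ both $Y_1-\mu(u_n)$ and $Y_1-\mu(u)$ tend to zero in probability.

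\subsection{Completing the Proof of Theorem \ref{wave}}

Choose $\varphi$ with $\varphi(z)=\frac12z\cdot Xz$ for $|z|\le1/3$, and let $c=\sigma''(v):X$. Then $\psi+c=0$ on $\{|x|\le\ell/4\}$, so there the driven process has the original rates. Start it from a fixed $h^\flat$ in the support of the initial law. By Lemma \ref{elem}(a) it stays within $C\log\ell$ of the process with law $\PP$ and the same clocks. In this proof the constants multiplying $\log\ell$ do not depend on $L$.

Lemma \ref{conseq} controls averages, and we now pass to single heights. Fix $x$ and $t$, and put
\[
p=\mathrm{Prob}\big(\tilde h_t(x)>a\mu ct+\eps a/2\big).
\]
Let $\delta_1=\eps/(100(1+\mu))$. Choose $r$ so that $\psi$ and $\varphi(\cdot/\ell)$ vary by at most $\delta_1$ over distances $2r\ell$. Let $h^+$ be the process started from $h^\flat$ with $c+\delta_1$ in place of $c$.

For $|z|\le2r\ell$, the process $h^+(\cdot+z)$ has larger upward rates and smaller downward rates than $h$. It starts above $h^\flat+v'\cdot z-\delta_1a-C\log\ell$. So for large $L$, the event
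\begin{equation}\label{high}
\tilde h_t^+(x+z)>a\mu ct+\eps a/4
\end{equation}
has probability at least $p$.

Let $G$ be a smooth bump supported within distance $r\ell$ of $x$. Take $M\sim\kappa_1\log\ell$, with $\kappa_1$ to be chosen. By positive correlation, with probability at least $p^M$, \eqref{high} holds at the centres of all $\Delta_j$ that meet the support of $G$. Now
\[
\ell^{-2}\sum_j\sum_{y\in\Delta_j}G(y)\tilde h(x_j)
=\Sigma(\tilde h)+\ell^{-2}\sum_y(G(y)-\bar G)\tilde h(y)+\bar G\,\ell^{-2}\sum_y\tilde h(y).
\]
On the event just described, the left side for $\tilde h_t^+$ exceeds $\bar G(a\mu ct+\eps a/4)$. By Lemmas \ref{static} and \ref{conseq}, the right side is at most $C\log\ell+\bar G(a\mu ct+\eps a/8)$, except with probability $\ell^{-30M}+e^{-\kappa\log^2\ell}$. Here $\kappa$ does not depend on $\kappa_1$. For large $L$ the two bounds are incompatible, so
\[
p^M\le\ell^{-30M}+e^{-\kappa\log^2\ell}.
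\]
Taking $\kappa_1$ small gives $p\le\ell^{-20}$. The lower tail is treated in the same way.

Finally take a union bound over all cells and all times in $\ell^{-3}\ZZ$. Except with probability $O(\ell^{-20})$, no clock rings more than $30$ times between two such times. Replacing $v'$ by $v$ and $\mu c$ by $\A(u):X$ costs $C\log\ell+o(a)$. This proves \eqref{waveeq}. \qed

\section{Entropy and Dirichlet Form Bounds}\label{sec:ent}

Let $\mathcal E$ be the closed span of the forms $dF$. Let $\xi$ be the projection of $dV$ on $\mathcal E^\perp$, so that $\|\xi\|^2=\lan\xi,dV\ran=\mu$. Say that a form $\theta$ \emph{averages} if for each continuous $J$, uniformly on $\Sg$,
\[
\ell^{-2}\sum_fJ(x_f/\ell)\big(r_f^+\theta_f+r_f^-\theta_f\circ T_f\big)\to2\sum_{f:\,x_f=0}r_f^+\pi_u(\theta_f)\int J .
\]
Local forms average, by Lemma \ref{good}. The following lemma is proved in Section \ref{sec:flow}.

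\begin{lemma}\label{flow}
For each $\eps>0$ there is a form $\theta$ with $\|\theta-\xi\|\le\eps$ which is also defined for every flip on the torus with an endpoint in $\Sg$, and has the following properties. The sum $\sum_f\dv_f\theta_f$ over the torus vanishes on $\Sg$, and the products $\theta^2$ and $\theta\,dV$ average.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{ent}]
Fix $\eps>0$. Take $\theta$ as above and a local $F$ with $\|dV+dF-\xi\|\le\eps$. Let $\rho_s=q_s/\nu^0$, which is Lipschitz in $s$. As in \cite{bbp}, we follow a regularised logarithm of the density along the controlled process. Put
\[
W_s=(\rho_s+\delta)^{1/2}\exp\Big(\beta\Big[-\frac12\sum_x\psi(x)(h(x)-v'\cdot x)+\frac c2\,\Gamma_F+\lambda V\Big]\Big),
\]
and let $\mathsf L$ be the generator of the driven process. The exponential of
\[
\log W_t(h_t)-\log W_0(h_0)-\int_0^t\frac{(\partial_s+\mathsf L)W_s}{W_s}(h_s)\,ds
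\]
has $\PP$-mean at most one. By the entropy inequality, the $\QQ$-mean of the displayed quantity is at most $\Ent(\QQ\|\PP)$.

Let $\delta\to0$. The term with $\partial_s$ contributes the increment of $\frac12\nu^0(\rho_s-\delta\log(\rho_s+\delta))$, which tends to zero. Also $\beta\Gamma_F=O(a)$ and $\Ent(q_0\|\nu')\le\Ent(\QQ\|\PP)+\log\ell$. We obtain
\begin{equation}\label{balance}
\tfrac12\Ent(q_t\|\nu')+\lambda a^2\EE_\QQ Y_t+\int_0^t\mathcal D_s\,ds\le\tfrac32\Ent(\QQ\|\PP)+\int_0^t\mathcal I_s\,ds+O(a),
\end{equation}
where
\[
\mathcal D_s=\ell^2\sum m\,(ye^{b/4}-y'e^{-b/4})^2,\qquad
\mathcal I_s=2\ell^2\sum m\,yy'\,(\cosh(\beta\zeta_f)-1).
\]
The sums run over faces $f$ and covers $\eta\in U_f$, and
\begin{gather*}
m=r_f^+\nu^0(\eta),\qquad y=\rho_s(\eta)^{1/2},\qquad y'=\rho_s(T_f\eta)^{1/2},\\
b=\beta(\psi(x_f)+c)(dV)_f,\qquad\zeta=\tfrac c2(dV+dF)+\lambda\,dV .
\end{gather*}

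For any form $\chi$, the sum $\sum m(y^2+y'^2)\chi_f$ is the $q_s$-mean of $\sum_f(r_f^+\chi_f+r_f^-\chi_f\circ T_f)$, and $q_s$ is carried by $\Sg$. Since $2yy'\le y^2+y'^2$ and $\zeta^2$ averages,
\[
\mathcal I_s\le a^2(\|\zeta\|^2+o(1))\le a^2\big(\tfrac14c^2\mu+\lambda c\mu+C\lambda^2+C\eps+o(1)\big).
\]

For the Dirichlet form, completing a square gives
\[
(ye^{b/4}-y'e^{-b/4})^2\ge\frac{\beta c\,\theta_f}2\,(y^2e^{b/2}-y'^2e^{-b/2})-\frac{\beta^2c^2\theta_f^2}{16}\,(ye^{b/4}+y'e^{-b/4})^2 .
\]
Expand in $\beta$. The first order term is a multiple of $\sum m\theta_f(y^2-y'^2)=q_s(\sum_f\dv_f\theta_f)$, which is zero. The rest is at least $(y^2+y'^2)$ times
\[
\tfrac14\beta c\,\theta_f\,b-\tfrac18\beta^2c^2\theta_f^2-C\beta^3(1+\theta_f^2).
\]
Since $\psi$ has mean zero, averaging gives
\[
\mathcal D_s\ge a^2\big(\tfrac12c^2\lan\theta,dV\ran-\tfrac14c^2\|\theta\|^2-o(1)\big)\ge a^2\big(\tfrac14c^2\mu-C\eps-o(1)\big).
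\]
The terms $\frac14c^2\mu$ cancel in \eqref{balance}. As $\eps$ is arbitrary, \eqref{enteq} follows.
\end{proof}

\section{Proof of Lemma \ref{flow}}\label{sec:flow}

\subsection{A Divergence Free Flow}

Since $u\notin\ZZ^2$, we may assume that $u_1\notin\ZZ$. In this subsection and the next, a prime on a vertex or an edge denotes translation by $\e_1$. We write $K=K_u$, and $K_e$ for the signed weight of $e$. Configurations on $\G$ are understood to have an asymptotic slope in $\N^\circ$.

A \emph{defect} is a pair $\omega=(e,\hat\eta)$, where $e=(w,b)$ is an edge and $\hat\eta$ is a matching that misses exactly the black vertex $b$ and the white vertex $w'$. It is \emph{anchored} at the cell of $b$. Let $\eta$ be a cover that differs from $\hat\eta$ on finitely many edges. Restrict $K$ to a large finite vertex set matched by $\eta$. Define $m(\omega|\eta)$ as the ratio of the term of $\hat\eta$ in $K_e\adj K(b,w')$ to the term of $\eta$ in $\det K$. By Kasteleyn's sign rule, $m(\omega|\eta)$ is inversely proportional to the weight of $\eta$.

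There are two involutions on defects. The first, $\iota_\circ$, adds $e$ to $\hat\eta$ and removes the dimer $e_2$ that covered $w$; the new defect has edge $e_2$. The second, $\iota_\bullet$, adds $e'$ and removes the dimer $e_3'$ that covered $b'$; the new defect has edge $e_3$ and the same anchor. They pair the terms that cancel in the off-diagonal entries $(K\adj K)(w,w')$ and $((\adj K)K)(b,b')$. Since $K_{e'}=K_e$, both involutions reverse the sign of $m$.

For each vertex $s$ choose, periodically, a path from $s$ to $s'$. Let $\gamma_s$ take the values $\pm1$ alternately along it, starting with $-1$ if $s$ is white and with $+1$ if $s$ is black. The edge function
\[
\eta^\omega\doteq\hat\eta+1_e+\gamma_w
\]
has sum one at every vertex and is invariant under $\iota_\circ$. It has an integer height $h^\omega$, which can violate \eqref{height} only near $e$. The \emph{repair} $\rep(\omega)$ is the cover of the least height function above $h^\omega$, which is
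\[
f\mapsto\max_{f_*}\big(h^\omega(f_*)-\dd(f,f_*)\big).
\]
The \emph{route} of $\omega$ is the lexicographically first path as in Lemma \ref{elem}(b) from $\rep(\omega)$ to $\rep(\iota_\bullet\omega)$.

\begin{lemma}\label{cone}
Let $R_0$ be large and $R=R(\eta)$. At most $e^{CR}$ defects anchored at $0$ have a route that visits $\eta$, and they satisfy $|m(\omega|\eta)|\le e^{CR}$. These defects and their routes are modifications of $\eta$ inside $\{|x|\le R\}$, and the modifications depend only on $\eta$ in $\{|x|\le R+C\}$.
\end{lemma}

\begin{proof}
A geodesic for $\dd$ crosses boundedly many violated edges. Hence the repair raises $h^\omega$ by at most $C$. If it raises $f$, a geodesic from $f$ to the maximiser $f_*$ crosses a violated edge, and therefore $h^\omega(0)-h^\omega(f)\ge\dd(f,f_0)-C$. By Lemma \ref{elem}(c) this holds for finitely many $f$, so routes are well defined. The function $h^{\iota_\bullet\omega}$ is a bounded modification of $h^\omega$ near the origin.

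Suppose that the route visits $\eta$, with height $h$. It follows that $h^\omega$ and all heights on the route lie within $C$ of $h$, and agree with $h$ outside
\[
J=\{f:h(0)-h(f)\ge\dd(f,f_0)-C_1\}
\]
for a constant $C_1$. If $f\in J$, then so is every face on a geodesic from $f$ to $f_0$. By flatness and Lemma \ref{elem}(c), $J$ has no face with $R-C\le|x_f|\le R$. Thus $J$ lies in $\{|x|<R-C\}$. The repairs are therefore the least height functions above $h^\omega$ and $h^{\iota_\bullet\omega}$ with the boundary values of $h$ on this square. This proves the last assertion.

The bound $e^{CR}$, in place of $e^{CR^2}$, comes from the rigidity of frozen states. On $J$ we have $h(f)-h(0)=h_p(f)+O(1)$ for a corner $p$ depending on $f$. Let $D_p$ be $h^\omega-h(0)-h_p$, truncated at the levels $\pm C_2$ for a large constant $C_2$. Then $h$ and the functions $D_p$ on $\{|x|\le R\}$ determine $h^\omega$. By Lemma \ref{elem}(d), $D_p$ is monotone along $z$ and $z'$ outside a bounded set. On each coset of $\ZZ z+\ZZ z'$, cover the complement of that set by four coordinate half-planes. In each of them the level sets of $D_p$ are bounded by staircases of length $O(R)$. So there are at most $e^{CR}$ choices.

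Along each line in direction $z$ or $z'$, $D_p$ changes value a bounded number of times. The same is true with $h$ in place of $h^\omega$. So, apart from $O(R)$ faces of $J$, both $h^\omega-h_p$ and $h-h_p$ are invariant under $z$ and $z'$ on a large fixed neighbourhood of the face, for the relevant $p$. Extending them periodically and using Lemma \ref{elem}(d), we see that both are locally constant there. Hence $\hat\eta$ and $\eta$ differ on $O(R)$ edges, which bounds $m$.
\end{proof}

For $\eta\in U_f$ put
\[
g_f^y(\eta)\doteq\frac1{r_f^+}\sum_{\omega\text{ anchored at }y}m(\omega|\eta)\,n_\omega(\eta,f),\qquad g_f\doteq\sum_yg_f^y,
\]
where $n_\omega(\eta,f)$ is the net number of passages of the route from $\eta$ to $T_f\eta$. By Lemma \ref{cone}, $g_f^y$ and $g_f^y\circ T_f$ are bounded by $e^{CR_y}1_{\{|x_f-y|\le R_y\}}$. They depend only on the cover within distance $R_y+C$ of $y$. In particular $g$ is defined on the torus for flips with an endpoint in $\Sg$.

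Dropping the terms with $R_y>n$ leaves a local function. By the Cauchy--Schwarz inequality, the squares of the errors sum over $f$ to at most $C\sum_ye^{C_3R_y}1_{\{R_y>n\}}$, for some $C_3$. We take $C_*=C_3+1$. By Lemma \ref{good}, $\|g\|<\infty$, and $g^2$ and the product of $g$ with any local form average.

Let $O_e(\eta)$ be the sum of $m(\omega|\eta)$ over the defects with edge $e$ and repair $\eta$. The involutions $\iota_\bullet$ and $\iota_\circ$ give, respectively,
\[
\sum_f\dv_fg_f^y=2\sum_{e:\ b\text{ in cell }y}O_e,\qquad\sum_{e\ni w}O_e=0 .
\]
Summing over the torus,
\begin{equation}\label{divfree}
\sum_f\dv_fg_f=0\quad\text{on }\Sg .
\end{equation}

Take $\varphi=0$, so that $\nu'=\nu^0$. Multiply \eqref{divfree} by $\ell^{-2}\Gamma_F1_\Sg$, integrate against $\nu^0$ and sum by parts. Flips between $\Sg$ and $\Sg^c$ contribute at most $\ell^C\nu(\Sg^c)$. Since $g\,dF$ averages, the limit is $\lan g,dF\ran=0$. Thus $g\perp\mathcal E$.

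\subsection{The Volume Carried by the Flow}

\begin{lemma}\label{volume}
$|\lan g,dV\ran|=\frac2\pi|\sin\pi u_1|>0$.
\end{lemma}

\begin{proof}
We will use the identity
\begin{equation}\label{monomer}
\pi_u(O_e)=K_eK^{-1}(b,w'),
\end{equation}
which is proved in Section \ref{sec:monomer}. Define a translation invariant signed measure on defects by
\[
\mathfrak m=\int\pi_u(d\eta)\sum_{\omega:\,\rep(\omega)=\eta}m(\omega|\eta)\,\delta_\omega .
\]
By the Gibbs property both involutions reverse its sign. The integrals below are over defects anchored at $0$, and converge absolutely by Lemmas \ref{good} and \ref{cone}. For a finitely supported edge function with sum zero at every vertex, let $V$ denote the sum over reference faces of its finitely supported height. By translation invariance,
\[
\lan g,dV\ran=\int V\big(\rep(\iota_\bullet\omega)-\rep(\omega)\big)\,\mathfrak m(d\omega).
\]
Write
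\[
\rep(\omega)=(\hat\eta+1_{e'}+\gamma_b)+\square_e+(\rep(\omega)-\eta^\omega),\qquad\square_e\doteq1_e+\gamma_w-1_{e'}-\gamma_b .
\]
The first bracket is invariant under $\iota_\bullet$. So the integral equals $-2\int[V(\square_e)+V(\rep(\omega)-\eta^\omega)]\,d\mathfrak m$. The second term is invariant under $\iota_\circ$. Anchoring at $w$ instead of $b$, we see that its integral vanishes. Hence
\begin{equation}\label{volsum}
\lan g,dV\ran=-2\sum_{e\bmod\ZZ^2}V(\square_e)\,K_eK^{-1}(b,w').
\end{equation}

The alternating sum of $\square_e$ along a path from a vertex $s$ to $s+z$ bounds a quadrilateral whose opposite sides are translates by $z$ and by $\e_1$. Its signed number of reference faces is $\pm z_2$, with a fixed sign. Therefore $V(\square_e)=\pm(x_b-x_w)_2+\alpha(b)-\alpha(w)$ for a periodic function $\alpha$, where $x_b,x_w$ are the cells of $b,w$. The terms with $\alpha$ drop out of \eqref{volsum}, as they multiply off-diagonal entries of $KK^{-1}$ and $K^{-1}K$. In Fourier variables the remaining sum is, up to sign,
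\[
\int e^{-ik_1}\Tr\big(-i\,\partial_{k_2}K(k)\,K(k)^{-1}\big)\frac{dk}{4\pi^2}=\int_{-\pi}^{\pi}e^{-ik_1}\,n(k_1)\,\frac{dk_1}{2\pi},
\]
where $n(k_1)$ is the winding number of $P_u(k_1,\cdot)$ around zero. By (K2), $n$ is constant apart from opposite unit jumps at $\pm k_1(u)$. So the last integral is $\pm\pi^{-1}\sin\pi u_1$.
\end{proof}

\subsection{Harmonic Forms}

Write $f\sim f'$ if two faces share an edge, and $f\perp f'$ if they are distinct and do not. If $f\perp f'$, then $T_f$ and $T_{f'}$ commute and $T_{f'}$ preserves $U_f$. If $f\sim f'$, the two faces cannot both be raised in the same cover, nor both be lowered.

Let $f\perp f'$, and let $F$ be local and vanish off $U_f\cap U_{f'}$. Place $\dv_{f'}F$ at $f$ and $-\dv_fF$ at $f'$, and sum over translations. We call a linear combination of such forms a \emph{cycle}. Cycles are local. Their total divergence on the torus is zero, because $\dv_f$ and $\dv_{f'}$ commute. Summation by parts shows that their closed span $\mathcal C$ is orthogonal to $\mathcal E$ and to $dV$.

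\begin{lemma}\label{hodge}
The space $(\mathcal E\oplus\mathcal C)^\perp$ has dimension at most one.
\end{lemma}

\begin{proof}
{\em Step 1: a Laplacian on forms.} For a local form $\theta$ put $\dv\theta=\sum_{x_f=0}\dv_f\theta_f$ and $(\curl\theta)_{ff'}=1_{U_f\cap U_{f'}}(\partial_f\theta_{f'}-\partial_{f'}\theta_f)$. Define
\[
(\mathcal L\theta)_f\doteq(d\dv\theta)_f-\sum_{f'\perp f}\dv_{f'}(\curl\theta)_{ff'} .
\]
Then $\mathcal L\theta\in\mathcal E\oplus\mathcal C$, and
\[
-\lan\theta,\mathcal L\theta\ran=\sum_x\pi_u(\dv\theta\;\tau_x\dv\theta)+\frac12\sum_{x_f=0}\sum_{f'\perp f}r_f^+r_{f'}^+\pi_u\big((\curl\theta)_{ff'}^2\big)\ge0 .
\]
The first sum has finitely many nonzero terms and is a limit of normalised variances.

Now expand $(d\dv\theta)_f=1_{U_f}\sum_{f'}\partial_f\dv_{f'}\theta_{f'}$ according to the cases $f'=f$, $f'\sim f$ and $f'\perp f$. This gives $\mathcal L=\mathcal L_0+\mathcal B-(r^++r^-)$, where on $U_f$
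\[
(\mathcal L_0\theta)_f=\sum_{f'\perp f}\dv_{f'}(1_{U_{f'}}\partial_{f'}\theta_f),\qquad
(\mathcal B\theta)_f=\sum_{f'\sim f}\big(r_{f'}^+\,\theta_{f'}\circ T_f+r_{f'}^-\,\theta_{f'}\circ T_{f'}\big).
\]
The operator $\mathcal B$ is bounded, symmetric and positivity preserving. The operator $\mathcal L_0$ generates the reversible Glauber dynamics on $U_f$ with $f$ and its neighbours held fixed, and local functions are a core for it \cite[Theorem I.3.9 and Proposition IV.4.1]{lig}. So $\mathcal L$ is essentially self-adjoint, and $(\mathcal E\oplus\mathcal C)^\perp$ lies in the kernel of its closure.

{\em Step 2: positivity.} Taking absolute values does not increase the nonnegative quadratic form of $-\mathcal L$. So the kernel contains the positive and negative parts of its elements. Let $\zeta\ge0$ be in the kernel, and let $\mathcal Q_0$ be the Dirichlet form of $\mathcal L_0$. Testing against $\chi=(1-\zeta/\eps)^+$ gives
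\[
\lan\chi,\mathcal B\zeta\ran-\mathcal Q_0(\chi,\zeta)=\lan\chi,(r^++r^-)\zeta\ran\le C\eps .
\]
Both $\lan\chi,\mathcal B\zeta\ran$ and $-\mathcal Q_0(\chi,\zeta)$ have nonnegative integrands. Colour an upward flip $(h,f)$ according to whether $\zeta_f(h)=0$. Letting $\eps\to0$, we find that almost surely:
\begin{enumerate}[(i)]
\item flipping a face $f'\perp f$ does not change the colour of $(h,f)$;
\item two consecutive upward flips at adjacent faces have the same colour.
\end{enumerate}
By the Gibbs property these hold simultaneously for all finite modifications of a $\pi_u$-typical $h$.

{\em Step 3: irreducibility.} Consider two such modifications in which $f$ can be raised from level $n$. They agree at $f$ and its neighbours. By (i) and Lemma \ref{elem}(b), the colour therefore depends only on $(f,n)$.

Since $u\in\N^\circ$, the functions $h\wedge(n+\dd(f,\cdot))$ and $h\vee(n-\dd(\cdot,f))$ are finite modifications of $h$ for all $n$. So any two pairs $(f,n)$ and $(f',n')$ occur in a common path of upward flips. Consecutive flips in this path are at distinct faces. By (ii) they commute if their colours differ, so the path can be rearranged with either colour first. If $n'-n$ is large, however, $(f,n)$ must precede $(f',n')$. These two pairs then have the same colour, and consequently all pairs do.

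The common colour is translation invariant, hence deterministic. So every nonzero element of the kernel has a strict sign, and two such elements cannot be orthogonal.
\end{proof}

\subsection{Completing the Proof of Lemma \ref{flow}}\label{sec:complflow}

Since $g\perp\mathcal E$, Lemma \ref{volume} gives $\lan g,\xi\ran=\lan g,dV\ran\ne0$. In particular $\mu=\|\xi\|^2>0$. As $\xi$ is orthogonal to $\mathcal E\oplus\mathcal C$, it spans the orthogonal complement, by Lemma \ref{hodge}. Hence
\[
\xi-\frac{\mu}{\lan g,\xi\ran}\,g\in\mathcal C .
\]
Take $\theta$ to be $\mu g/\lan g,\xi\ran$ plus a cycle within $\eps$ of this difference. \qed

\section{Proofs of Lemmas \ref{static} and \ref{good}}\label{sec:eq}

Let $Z$ be the partition function of $\nu$. Let $K_\vartheta$ be its four Kasteleyn matrices, with periodic or antiperiodic boundary conditions. Kasteleyn's formula \cite{kos} reads $Z=\frac12\sum_\vartheta\pm\det K_\vartheta$, and $|\det K_\vartheta|\le Z$. If the four matrices are invertible, then
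\begin{equation}\label{mix}
\nu=\sum_\vartheta c_\vartheta\nu^\vartheta,\qquad c_\vartheta=\pm\frac{\det K_\vartheta}{2Z},\qquad\sum_\vartheta c_\vartheta=1,\qquad\sum_\vartheta|c_\vartheta|\le2 .
\end{equation}
Here $\nu^\vartheta$ is a signed measure of mass one on covers. It is determinantal with kernel $\mathsf K(e,\bar e)=(K_\vartheta)_e\,K_\vartheta^{-1}(b_e,w_{\bar e})$, where $b_e,w_e$ are the endpoints of $e$.

\subsection{The Inverse Kasteleyn Matrix}

Put $u_x=v+(a/\ell)\nabla\varphi(x/\ell)$. We index matrices by cells. The following lemma is a WKB construction; slowly varying perturbations of Kasteleyn matrices are also studied in \cite{dub}.

\begin{lemma}\label{inverse}
Each $K_\vartheta$ is invertible, and
\[
|K_\vartheta^{-1}(x,y)|\le\frac C{1+|x-y|},\qquad
|K_\vartheta^{-1}(x,y)-K_{u_y}^{-1}(x,y)|\le\frac C\ell\quad\text{if }|x-y|\le\log^2\ell .
\]
The constant is independent of $L$, locally uniform in $u$, and uniform for $\varphi$ bounded in $C^3$.
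\end{lemma}

\begin{proof}
Let $\Theta(x)=\pi a\varphi(x/\ell)$ and $k_x=\pi(u_x-v)$, which is the gradient of $\Theta$. By (K2), $P_{u_x}(k\pm k_x)$ vanishes at $k=\pm k(v)$ for every $x$. By admissibility, $\pm k(v)$ is at distance at least $\pi/(2\ell)$ from the Fourier grid of $\vartheta$. Take a smooth partition of unity $\chi_++\chi_-=1$ with $\chi_\pm=1$ near $\pm k(u)$, and put
\[
\mathsf Q(x,y)=\sum_\pm e^{\pm i(\Theta(x)-\Theta(y))}\,\ell^{-2}\sum_{k\in\text{grid}}\frac{\chi_\pm}{P_{u_y}}(k\pm k_y)\,e^{ik\cdot(x-y)} .
\]

Split the symbol smoothly into pieces at dyadic distances $\rho\ge\kappa/\ell$ from its pole. The piece at distance $\rho$ has Fourier coefficients $O(\rho(1+\rho|z|)^{-3})$. By Poisson summation the inner normalised sum is $O((1+|x-y|)^{-1})$, and it differs from the corresponding integral by $O(1/\ell)$. If the symbol is multiplied by a smooth function that vanishes at the pole, the bound improves to $O((1+|x-y|)^{-2})$.

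Let $\mathsf P$ and $\mathsf A$ be the finite range operators whose rows at $x$ have symbols $P_{u_x}$ and $\adj K_{u_x}$. Since $B(x)=\nabla\sigma(u_x)+O(a^2\ell^{-2})$, we have $K_\vartheta\mathsf A=\mathsf P+O(a^2\ell^{-2})$, with a finite range error. The row at $x$ of $e^{\mp i\Theta}\mathsf Pe^{\pm i\Theta}$ has symbol $P_{u_x}(k\pm k_x)+O(a\ell^{-2})$. The difference $P_{u_x}(k\pm k_x)-P_{u_y}(k\pm k_y)$ has coefficients $O(a\ell^{-2}|x-y|)$ and vanishes at the pole. So up to an error $O(a^2\ell^{-2}(1+|x-y|)^{-1})$, the entry $(K_\vartheta\mathsf{AQ})(x,y)$ equals
\[
\sum_\pm e^{\pm i(\Theta(x)-\Theta(y)-k_y\cdot(x-y))}\,\check\chi_\pm(x-y).
\]
The Fourier coefficients $\check\chi_\pm$ decay rapidly, and the phase is $O(a\ell^{-2}|x-y|^2)$. Hence
\[
K_\vartheta\mathsf{AQ}=I+\mathsf E,\qquad|\mathsf E(x,y)|\le Ca^2\ell^{-2}(1+|x-y|)^{-1}.
\]

The row and column sums of $|\mathsf E|$ are $O(a^2/\ell)$. The Neumann series gives $K_\vartheta^{-1}=\mathsf{AQ}+O(a^2\ell^{-2}\log\ell)$ entrywise, and the first bound follows. For the second, linearise $\Theta$ at $y$, replace $u_x$ by $u_y$ in $\mathsf A$, and replace the sum over $k$ by the integral.
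\end{proof}

In particular, with $\bar h(x)=h(x)-v\cdot x-a\varphi(x/\ell)$,
\begin{equation}\label{mean}
\nu^\vartheta(\nabla\bar h(x))=O(1/\ell).
\end{equation}

\subsection{Proof of Lemma \ref{static}}

We first show that for a small constant $\lambda$ of either sign,
\begin{equation}\label{points}
\nu\big(e^{\lambda M\Sigma(\bar h)}\big)\le\ell^{CM}.
\end{equation}
For an edge $e$ in $\Delta_j$ write $\lan e\ran=1+|e-x_j|$. Compute each difference $h(x_j)-h(y)$ along a dual path that follows a straight segment. Up to a constant this gives $M\Sigma=\sum_eA_e\eta_e$, with $|A_e|\le C/\lan e\ran$. Put $t_e=e^{\lambda A_e}-1$. Then
\[
\nu^\vartheta\big(e^{\lambda\sum A_e\eta_e}\big)=\det(I+\X),\qquad\X=\operatorname{sgn}(t)\,|t|^{1/2}\,\mathsf K\,|t|^{1/2},
\]
and $|\X(e,\bar e)|\le C|\lambda|\,\mathsf m(e,\bar e)$, where
\[
\mathsf m(e,\bar e)=\lan e\ran^{-1/2}\lan\bar e\ran^{-1/2}(1+|e-\bar e|)^{-1}.
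\]
Write $\X=\X_0+\X_1$, where $\X_0$ is the block diagonal part for the partition $\{\Delta_j\}$.

Two rectangles at distance $i\ge1$ in the array contribute $O(i^{-2})$ to $\|\X_1\|_{HS}^2$. So $\|\X_1\|_{HS}^2\le CM\log\ell$. The Schur test with weights $\lan e\ran^{-1}$ gives $\|\X_0\|\le C|\lambda|\le\frac12$. Within a block, let $\rho\ge\rho'$ be the larger and smaller of $\lan e\ran,\lan\bar e\ran$. The square of the block of $\mathsf m$ has entries at most
\[
C\rho^{-3/2}\rho'^{-1/2}\log\frac{4\rho}{\min\{\rho',1+|e-\bar e|\}} .
\]
Summing over dyadic ranges of $\rho$ and $\rho'$ gives $|\Tr\X_0^3|+\|\X_0^2\|_{HS}^2\le CM\log\ell$.

Expand $\log\det(I+\X_0)$ in a power series. Apply Carleman's inequality $\log|\det(I+\mathsf Y)|\le\operatorname{Re}\Tr\mathsf Y+\frac12\|\mathsf Y\|_{HS}^2$ to $\mathsf Y=(I+\X_0)^{-1}\X_1$, which has trace zero. Since $\Tr\X^2=\Tr\X_0^2+\Tr\X_1^2$, we get
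\[
\log|\det(I+\X)|\le\Tr\X+\tfrac12|\Tr\X^2|+CM\log\ell .
\]
Up to errors $O(M\log\ell)$, $\Tr\X$ is $\lambda$ times the $\nu^\vartheta$-mean of $\sum A_e\eta_e$, and $\Tr\X^2$ is $-\lambda^2$ times its $\nu^\vartheta$-variance. By \eqref{mean}, the mean of $M\Sigma(\bar h)$ is $O(M)$.

To bound the variance we use two other families of paths. Go straight from $x_j$ to a uniform point of a square of side $\ell/(10n)$ at the left end of $\Delta_j$, and then to $y$ along an L-shaped path. The resulting coefficients $A'$ are $O(1/\lan e\ran)$ in a cone to the left of $x_j$, and $O(n/\ell)$ elsewhere. Define $A''$ in the same way on the right. All three families give the same function of $\eta$, up to constants. So the variance equals the covariance of $\sum A'_e\eta_e$ and $\sum A''_e\eta_e$. As the two cones are disjoint, its modulus is at most
\[
C\sum_{e,\bar e}|A'_e|\,|A''_{\bar e}|\,(1+|e-\bar e|)^{-2}\le CM\log\ell .
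\]
Together with \eqref{mix} this proves \eqref{points}.

Let $|x-y|\le\ell/4$. Apply \eqref{points} with $M=1$ to the fundamental squares centred at $x$ and at $y$, with $G$ the indicator of their intersection. It follows that with probability tending to one, $|\bar h(x)-\bar h(y)|\le C\log\ell$ for all such pairs. This leaves $O(\log^2\ell)$ possible mean slopes, and one of them satisfies (a). Part (b) follows from \eqref{points} after enlarging $C_0$.

For (c), solve $-\sigma''(v):D^2\phi=G_0-\int G_0$ on the unit torus, translate $\phi$ along with $G_0$, and put
\[
\Psi=\frac a\ell\sum_x\sigma''(v)\nabla\phi(x/\ell)\cdot\nabla\bar h(x).
\]
Tilting $\nu_\varphi$ by $e^{s\Psi}$ gives $\nu_{\varphi+s\phi}$. By \eqref{mean} for that measure, $|\nu_{\varphi+s\phi}(\Psi)|\le C|s|a^2+Ca$. Integrating in $s$ gives $\log\nu(e^{s\Psi})\le Cs^2a^2+Ca$ for $|s|\le1$. When the mean slope is $v'$, summation by parts gives $\Psi=\beta\sum_x(G(x)-\bar G)\tilde h(x)+O(a)$. Markov's inequality finishes the proof. \qed

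\subsection{Proof of Lemma \ref{good}}

For a square matrix $\X$ with singular values $s_i$, let $\Lambda_\eps(\X)=\sum_i\log(s_i+\eps)$. The inequalities of Weyl and Mirsky give
\begin{equation}\label{weyl}
\log|\det(\X+\mathsf E)|\le\Lambda_\eps(\X)\ \text{ if }\|\mathsf E\|\le\eps,\qquad
|\Lambda_\eps(\X)-\Lambda_\eps(\X')|\le\eps^{-1}\|\X-\X'\|_{\rm tr}.
\end{equation}
Let $n_0=\lfloor\ell^{1/10}\rfloor$. Consider a grid of $n=n_0^2$ points $y_j$ with spacing $\lfloor\ell/n_0\rfloor$. Restrict $K_\vartheta^{-1}$ to the neighbourhoods of radius $O(\log\ell)$ of these points. By Lemma \ref{inverse}, its part off the diagonal blocks has norm $o(1)$.

{\em Local functions.} Prescribe the dimers that cover a fixed finite vertex set around each $y_j$. By \eqref{mix} and \eqref{weyl}, their joint probability is at most $2\prod_j(p_j+o(1))$, where $p_j$ is the $\pi_u$-probability of the $j$th pattern. Hence for $|\lambda|\le1$,
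\[
\nu\Big(\exp\Big(\lambda\sum_jJ(y_j/\ell)\big(\tau_{y_j}F-\pi_u(F)\big)\Big)\Big)\le2e^{n(C\lambda^2+o(1))}.
\]
So a fixed deviation of the grid average has probability at most $e^{-\kappa n}$. The average over the torus is the mean of the averages over the $\ell^2$ translates of the grid. A union bound, and a diagonal argument over a countable dense family of pairs $(F,J)$, give the third property of $\Sg$.

{\em Flatness.} Let $r\le\log\ell$, and tile $\{|x|\le2r\}$ by squares of side $\lfloor\delta_1r\rfloor$, with $\delta_1$ small. Heights are Lipschitz. So if the mean of $\nabla h$ over each square is within $\delta_0/4$ of $u$, then $h$ is flat at radius $r$.

Let $I$ be a set of grid points. For $j\in I$ choose one such square $S_j$ near $y_j$, and a vector $\lambda_j\in\{\pm\lambda\e_1,\pm\lambda\e_2\}$. With $B=\nabla\sigma(u)$, we claim that
\begin{equation}\label{szego}
\nu\Big(\exp\sum_{j\in I}\lambda_j\cdot\sum_{x\in S_j}\nabla h(x)\Big)\le2\exp\sum_{j\in I}|S_j|\big(\mathfrak f(B+\lambda_j)-\mathfrak f(B)+o(1)\big)
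\end{equation}
as $r,\ell\to\infty$. Apart from the linear term due to $\eta^0$, the left side is $\sum_\vartheta c_\vartheta\det(I+K_\vartheta^{-1}\delta K)$, where $\delta K$ is the change of weights. Restrict this matrix to the support of $\delta K$. Its $j$th diagonal block is within $o(|S_j|)$, in trace norm, of the Toeplitz matrix on $S_j$ with symbol $(K^B)^{-1}K^{B+\lambda_j}$. Indeed, the $O(r)$ boundary rows and columns each have norm $O(\sqrt{\log r})$. The map $u\mapsto K_u(\cdot)^{-1}$ is H\"older continuous into $L^1$, and a Toeplitz matrix has trace norm at most $C|S_j|$ times the $L^1$ norm of its symbol.

By the Avram--Parter theorem for integrable matrix symbols \cite{tilli}, $|S_j|^{-1}\Lambda_\eps$ of the Toeplitz matrix converges to the mean of $\Lambda_\eps$ of the symbol. As $\eps\to0$, this decreases to the mean of $\log|\det K^{B+\lambda_j}/\det K^B|$. With \eqref{weyl} this proves \eqref{szego}.

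Since $\nabla\mathfrak f(B)=u$, Markov's inequality with small $\lambda$ gives
\[
\nu(R_{y_j}>r\text{ for all }j\in I)\le2e^{-\kappa r^2|I|},\qquad r_1\le r\le\log\ell,
\]
for some $r_1$. The case $|I|=1$ gives the tail bound under $\pi_u$ in the limit. It also shows that $\max_yR_y\le r_2\doteq\log\ell/(20(C_*+1))$, except with probability $e^{-\kappa\log^2\ell}$.

For $r_1\le r\le r_2$ put $i=\lceil ne^{-(C_*+1)r}\rceil\ge\ell^{1/10}$. If $r_1$ is large, the probability that $i$ grid points have $R>r$ is at most $2(en/i)^ie^{-\kappa r^2i}\le e^{-i}$. A union bound over $r$ and over translates of the grid gives the second property of $\Sg$. \qed

\subsection{Proof of \eqref{monomer}}\label{sec:monomer}

Take $\varphi=0$. By Lemma \ref{inverse}, $\sum_\vartheta c_\vartheta K_eK_\vartheta^{-1}(b,w')$ converges to $K_eK_u^{-1}(b,w')$. Expanding the cofactors writes this quantity as a sum over the defects $\omega=(e,\hat\eta)$ on the torus. Each term is at most $C/Z$ times the weight of $\hat\eta$ in absolute value.

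Suppose that $h^\omega$ is flat at a large radius $r$. As in Lemma \ref{cone}, the repair $\eta$ is then made inside $\{|x|\le r\}$. So the term of $\omega$ equals $m(\omega|\eta)\nu(\eta)$, up to a factor $1+o(1)$ due to $v\ne u$. As $\ell\to\infty$ and then $r\to\infty$, the sum of these terms tends to $\pi_u(O_e)$, by Lemma \ref{cone} and dominated convergence.

It remains to show that the other matchings have total weight at most $Ce^{-\kappa r^2}Z$. Fix a path from $b$ to $w'$, and fix the dimers of $\hat\eta$ that meet it. There are boundedly many choices. Remove the vertices of the path and of these dimers, which form a connected set of even cardinality. A contractible cycle in the remaining graph encloses all or none of this set, so Kasteleyn's formula still applies. The new determinants are those of matrices that differ from $K_\vartheta+\delta K$ in boundedly many entries near the origin. In the proof of \eqref{szego} with $|I|=1$, this adds a perturbation of trace norm $O(r)$. So \eqref{szego} and the resulting bound $Ce^{-\kappa r^2}$ hold for these matchings too. \qed

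\section{Proof of Lemma \ref{tight}}\label{sec:facet}

We use a standard bound of Davies type \cite{davies}. Consider the stationary dynamics on a set of $O(N^2)$ faces. Suppose that $|\partial_f\Psi|\le C$, and that $\sum_f(r_f^++r_f^-)(\partial_f\Psi)^2\le mN^2$ on a set $E$. For fixed $s,t>0$, large $N$ and $t'\le t$,
\begin{equation}\label{dav}
\mathrm{Prob}\big(\Psi(h_{N^2t'})-\Psi(h_0)\ge sN^3,\ h\text{ stays in }E\big)\le\exp\Big(-\frac{s^2N^2}{4mt}\Big).
\end{equation}
Indeed, kill the generator off $E$ and conjugate it by $e^{\lambda\Psi}$. By reversibility, and since $\cosh x-1\le x^2$ for small $x$, its quadratic form is at most $\lambda^2mN^2$. Now apply Markov's inequality with $\lambda=s/(2mtN)$.

\subsection{Tightness}

Apply \eqref{dav} to $\Psi=\sum_xG(x/N)h(x)$, with $G$ smooth and compactly supported. The initial state has stationary probability at least $e^{-CN^2}$, and for small $t$ the exponent in \eqref{dav} outweighs this. A union bound over pairs of integer times shows that $N^{-3}\Psi(h_{N^2t})$ is asymptotically equicontinuous in $t$, in probability. Together with the spatial bound in Lemma \ref{elem}(c), this gives all the assertions other than (V2).

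\subsection{The Mobility at a Gaseous Slope}

Let $p$ be gaseous. By (K3), the cocycle $h(x)-h(0)-p\cdot x$ is bounded in $L^2(\pi_p)$. So it equals $\tau_x\zeta-\zeta$ for some $\zeta\in L^2(\pi_p)$. It is integer valued, and therefore $\zeta$ is constant modulo one, by ergodicity. It follows that the average $\bar h_n$ of $h$ over $\{|x|\le n\}$ converges in probability, modulo one, to a constant.

Choose a smooth $\varrho$ with $\varrho(s+1)=\varrho(s)+1$ and with $\varrho'=0$ near that constant. Then $F=\varrho(\bar h_n)-h(0)$ is a local function. The quantity $(dV+dF)_f$ is a sum of $(2n+1)^2$ terms of size $O(n^{-2})$, each of which vanishes with probability tending to one. Thus $\mu(p)=0$, and the proof of Theorem \ref{mob} is complete.

\subsection{Proof of (V2)}

Suppose that (V2) fails for some $H$ in the support. The reverse inequality is treated in the same way. After shifting space and heights, there are $c,r>0$ such that $H(t_0,0)=0$ and
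\[
H(t,x)\le p\cdot x-c(t_0-t)\qquad\text{for }|x|\le r,\ t_0-r\le t\le t_0 .
\]
Let $\delta>0$ be small, and put $t=\delta/c$ and $\eps=\delta/100$. Let $S=\{|x|\le r/2\}$ and $S'=\{|x|\le r/4\}$. Take a smooth $\chi$ with values in $[0,1]$, equal to one on $S'$ and to zero on $\partial S$. Consider the dynamics $h^*$ in $NS$ with boundary values $p\cdot x+O(1)$. Let $E_0$ be the set of its states within $\eps N$ of $p\cdot x-\delta N\chi(x/N)$. By (K4), $E_0$ has stationary probability at least $e^{-N^2I(\delta)-o(N^2)}$, where
\[
I(\delta)=\int_S\big(\sigma(p-\delta\nabla\chi)-\sigma(p)\big)=O(\delta).
\]
If $\sigma$ is differentiable at $p$, then $I(\delta)=o(\delta)$.

Start $h^*$ from any state in $E_0$, and let $y\in NS'$. Translate $NS$ so that $y$ goes to the origin, and drive $h^*$ by the clocks of the original dynamics during $[N^2(t_0-t),N^2t_0]$. Suppose that $H^N$ is within $\eps$ of $H$. Then Lemma \ref{elem}(a) gives
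\[
h^*_{N^2t}(y)-p\cdot y\ge-4\eps N .
\]
So this event has probability bounded below, uniformly in $y$, in the starting state and in $N$ along the subsequence. By positive correlation, the same is true of the intersection of these events over a fixed fine net in $S'$. On that intersection, $h^*$ has risen by at least $\delta N/4$ throughout $NS'$.

Fix a smooth $G\ge0$, supported in $S'$ and not identically zero. For a local $F$ put $\Psi=\sum_xG(x/N)(h(x)+\tau_xF)$. We have shown that in the stationary process, $\Psi$ increases by $\kappa\delta N^3$ in time $N^2t$ with probability at least $e^{-N^2I(\delta)-o(N^2)}$.

If $\sigma$ is differentiable at $p$, take $F=0$. Then \eqref{dav} gives $I(\delta)\ge\kappa\delta$, a contradiction.

If $p$ is gaseous, let $m>0$ be arbitrary. Up to $o(N^2)$, $\sum_f(r_f^++r_f^-)(\partial_f\Psi)^2$ is bounded by the sum over $NS$ of the translates of a local function with $\pi_p$-mean $C\|dV+dF\|_p^2$. Since $\mu(p)=0$, we can choose $F$ so that $|S|$ times this mean is less than $m/2$. The set $E$ in \eqref{dav} then has stationary probability at least $1-e^{-\kappa(m)N^2}$. Otherwise, by (K4), the measures conditioned on $E^c$ would have a spatially averaged limit with mean slope $p$ and specific free energy $\sigma(p)$. That limit would differ from $\pi_p$, contrary to (K1).

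The stationary process therefore leaves $E$ with probability at most $CN^4e^{-\kappa(m)N^2}$. Now \eqref{dav} gives $I(\delta)\ge\min\{\kappa\delta/m,\kappa(m)\}$, with the first $\kappa$ independent of $m$. Taking first $m$ and then $\delta$ small contradicts $I(\delta)=O(\delta)$. \qed

\section{Proof of Lemma \ref{uniq}}\label{sec:uniq}

Suppose that two solutions satisfy $H_1>H_2$ at some point with time less than $T$. Put
\[
W(z)=\eps\log\sum_{p\text{ corner}}e^{p\cdot z/\eps},\qquad
\Xi=H_1(t,x)-H_2(s,y)-\frac{(t-s)^2}{2\alpha}-\frac\delta{T-t}.
\]
The function $W$ is convex, with $W\ge\Phi$, $W(0)=O(\eps)$ and $\nabla W\in\N^\circ$. The last property is what allows us to ignore frozen slopes.

For small $\eps$ and $\delta$, the maximum of $\Xi-W(x-y)$ on $[0,T)\times[0,T+1]\times\overline\Omega^2$ is bounded below by a positive number independent of $\alpha$. If $x$ or $y$ lies on $\partial\Omega$, then $H_1(t,x)-H_2(s,y)\le\Phi(x-y)$. The same holds if $t=s=0$. So for small $\alpha$ all maximisers are interior. Fix one of them, let $\bar z=\bar x-\bar y$, and put $\bar W(z)=W(z)+\|z-\bar z\|_2^2$.

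For small $\zeta\in\RR^2$, let $\mathfrak M(\zeta)$ be the maximum of $\Xi-\bar W(x-y-\zeta)$. Its maximisers are interior, and their gradients $p_\zeta=\nabla\bar W(x-y-\zeta)$ tend to $p\doteq\nabla W(\bar z)$ as $\zeta\to0$.

Suppose that some $p_\zeta$ lies in $\N_r$. By the theorem on sums \cite[Theorem 3.2]{cil}, $H_1$ has a limiting superjet and $H_2$ a limiting subjet with common spatial gradient $p_\zeta$, with spatial Hessians $X_1\le X_2$, and with time derivatives $b_1>b_2$. Since $\A$ is continuous on the open set $\N_r$, (V1) passes to limiting jets. Hence
\[
0<b_1-b_2\le\A(p_\zeta):(X_1-X_2)\le0,
\]
which is impossible.

In the remaining case we use a constancy argument of the kind introduced in \cite{cgg}. All $p_\zeta$ are lattice points, so they equal $p$ for small $\zeta$. By strict convexity of $\bar W$, all maximisers have $x-y=\bar z+\zeta$. Using a maximiser for $\zeta$ as a competitor for $\zeta'$ gives
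\[
\mathfrak M(\zeta')\ge\mathfrak M(\zeta)+p\cdot(\zeta'-\zeta)-C|\zeta'-\zeta|^2 .
\]
So $\mathfrak M$ is affine near $0$, with gradient $p$. It follows that $\Xi-p\cdot(x-y)$ has a local maximum at $(\bar t,\bar s,\bar x,\bar y)$. Applying (V2) to $H_1$ and its reverse to $H_2$ gives
\[
\frac{\bar t-\bar s}\alpha+\frac\delta{(T-\bar t)^2}\le0\le\frac{\bar t-\bar s}\alpha,
\]
again a contradiction. \qed

\section{Proof of Lemma \ref{elem}}\label{sec:elem}

(a) An upward ring replaces $h(f)$ by the minimum of $h(f)+1$ and of the numbers $\eta_e^0+h(f_e^+)$ with $f_e^-=f$. This map is increasing and does not lower $h$. Downward rings are analogous. Positive correlation is the Harris--FKG inequality for Poisson processes \cite[Theorem 20.4]{lp}.

(b) We may assume that $h\le h'$. Average all $\ZZ^2$-periodic covers to get a strictly positive edge function, with real height $h^*$. Among the faces with $h<h'$, let $f$ minimise $h-h^*$. If $f$ could not be raised, there would be a vacant edge $e$ with $f_e^-=f$. Then $h<h'$ at $f_e^+$, and $h-h^*$ is strictly smaller there, which is impossible. So we can raise $f$ and repeat.

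(c) The lower bound follows from the functions $h_p$. By the Birkhoff--von Neumann theorem, $\N$ is the set of slopes of real solutions of \eqref{height} with periodic $\eta$. So $u\in\N$ if and only if every directed cycle of the dual graph on the unit torus has length at least $u\cdot z$, where $z$ is its displacement. Each side of $\N$ therefore has an outer normal $z$ that is the displacement of a cycle of length $\Phi(z)$. Every vector is within bounded distance of a nonnegative integer combination of two consecutive such normals, and $\Phi$ is linear on the cone they span. This gives the upper bound.

(d) Give all edges unit weight. The characteristic polynomial of $\G/n\ZZ^2$ is a product of $n^2$ copies of that of $\G/\ZZ^2$, with arguments rotated by roots of unity. Up to sign, its coefficients count the covers of each slope \cite{kos}. Its corner coefficients are thus $\pm1$, which proves the first claim.

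Draw an arrow from $f_e^-$ to $f_e^+$ for each edge $e$ that is vacant for $h_p$. By \eqref{height}, $h-h_p$ does not decrease along arrows. On $\G/2\ZZ^2$ this directed graph is strongly connected. Otherwise, adding to $h_p$ the indicator of a proper forward closed set would give a second cover of slope $p$.

Hence there is a directed walk from $f_0$ to some $f_0+z$, with $z\equiv\e_1\pmod2$, that visits a translate of every face. Cyclic shifts of this walk lead from any face $f$ to $f+z$. In the same way we find $z'\equiv\e_2\pmod2$, and $z,z'$ are linearly independent. \qed

\end{document}
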